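# Persistent knots and the flexibility of the vortex filament flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every knot and link type is carried by a solution of the vortex filament flow (the Localized Induction Equation) that moves periodically and never intersects itself. This follows from an approximation theorem: any almost periodic motion of a closed space curve is followed, as closely as we please and for all time, by a closed multiphase solution. When the motion is a periodic isotopy, the solution can be taken embedded and of the same knot type. The solutions are coils of coils, with pitch angles given by zeros of Legendre polynomials.

## Introduction

The Localized Induction Equation (LIE)
$$\gamma_t=\gamma_s\times\gamma_{ss},\tag{1}$$
where $s$ is arclength, is the simplest model of a thin vortex, and it is completely integrable. Since the equation is local, nothing in it keeps two strands from passing through each other. Calini and Ivey [C-I1] asked how far integrability nevertheless governs the topology of closed solutions. They raised the question of whether the conserved quantities are related to knot invariants, and they proposed to describe the knot types of the multiphase (finite-gap) solutions and to use these solutions to approximate general knotted curves.

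Much has since been learned about the curves that occur at a single instant. Closed finite-gap curves are dense among closed curves, by work of Grinevich [Gr] and of Klein and Kilian [K-K]. Every knot has a representative of constant torsion, by work of Ghomi and Raffaelli [G-R]. These results do not say what becomes of the knot as it moves.

Far less is known about knots that last. The rigidly moving filaments of Kida [Ki] are centerlines of elastic rods, and their knot types are the torus knots [I-S]. By deforming multiply covered circles, Calini and Ivey [C-I3] obtained iterated torus knots whose type is constant in time. We know of no other knot type for which a solution that stays embedded has been shown to exist.

A third line of work concerns helical waves on a filament. Waves of finite amplitude can slow a vortex ring, and even reverse its direction ([K-M], [B-H-T]). Jerrard and Smets [J-S, §5.2] constructed generalized solutions of (1) that follow a smooth solution at an altered speed, and observed that some of these, for circles, are limits of smooth solutions.

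In this paper we show that waves placed upon waves can produce any motion at all. We prove that the uniform limits, over all time, of closed multiphase solutions are exactly the almost periodic motions combined with a steady translation (Theorem 2.1). A periodic isotopy can be followed by an embedded solution which is itself periodic, up to a shift of the parameter (Theorem 2.2). In particular, *every knot and link type is carried by a periodic solution of the LIE that stays forever in an arbitrarily thin tube about a given representative.* A single solution can also visit any finite list of knots, so no nonconstant knot invariant is determined by the conserved quantities. Our solutions satisfy exact resonances among their frequencies. We show that resonance cannot be avoided when the knot is not invertible.

Part I studies the effect of adding one pair of branch points to a spectral curve. The filament is replaced by a thin coil around it. We find that when the cosine of the pitch angle is a zero of a Legendre polynomial, a flow of order $d$ in the LIE hierarchy for the core is reproduced by a flow of order $d-1$ for the coil. In Part II we first realize the given motion using two flows of very high order, one for the curve parameter and one for time. We then add coils until the orders are one and two. The frequencies are matched exactly, and this is why the approximation holds for all time.

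The use of successively finer spirals goes back to Nash [N]. Raising the genus of a spectral curve one small handle at a time is the method of [E-K-T] and [C-I3]. Sections 1.1 and 1.2 recast standard finite-gap theory (see [C-I2], [K-S]) in the form we need.

## I. The single coil

### 1.1 Cuts and phases

We identify $\mathbb R^3$ with $su(2)$, using a basis with $e_j^2=-I/4$ and, cyclically, $e_1e_2=-e_2e_1=e_3/2$. The bracket is then the cross product. Write $\mathrm{Ad}_Fv=FvF^{-1}$. For a unit vector $v$, the map $\mathrm{Ad}_{\exp(\theta v)}$ is rotation through $\theta$ about $v$. Let $\mathbb T=\mathbb R/2\pi\mathbb Z$ and
$$\nu(\varphi)=\cos\varphi\,e_1+\sin\varphi\,e_2 .$$
We use both the spectral parameter $\lambda$ and its inverse $z=1/\lambda$.

The *cut* with center $c\in\mathbb R$, radius $\delta>0$ and angle $\theta\in(0,\pi)$ is the arc $\{c+\delta e^{i\eta}:|\eta|\le\theta\}$ in the $z$-plane. Its endpoints are $E=c+\delta e^{i\theta}$ and $\bar E$. Off the cut, define
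$$R_*=\sqrt{(z-E)(z-\bar E)},\qquad \vartheta=\frac1{2i}\log\frac{z-\bar E}{z-E},\qquad Z(z;\varphi)=\exp\big(\vartheta(z)\nu(\varphi)\big),\tag{2}$$
with $R_*\sim z$ and $\vartheta\to0$ at infinity. Continuation along the real axis from $-\infty$ gives
$$R_*(c)=-\delta,\qquad \vartheta(c)=-\theta.\tag{3}$$
We have $Z(\bar z)^*=Z(z)^{-1}$. Since $R_*e^{i\vartheta}=z-\bar E$ and $R_*e^{-i\vartheta}=z-E$, the matrix $R_*\,\mathrm{Ad}_Ze_3$ is a polynomial in $z$.

A *configuration* is a list of $n\ge1$ disjoint cuts, none of which contains $0$. We write $Z_j$ for the matrix (2) of the $j$th cut, and $R\sim z^n$ for the product of the $n$ square roots.

**Lemma 1.1.** *For each configuration and each vector of phases $\varphi\in\mathbb T^n$, there is exactly one $SL(2,\mathbb C)$-valued function $Y$, holomorphic off the cuts and with $Y(\infty)=I$, such that $YZ_j(\cdot\,;\varphi_j)^{-1}$ extends holomorphically across the $j$th cut for every $j$. It is real-analytic in $\varphi$ and in the parameters of the cuts, and $Y(\bar z)^*=Y(z)^{-1}$.*

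*Proof.* Use the $Z_j$ as transition matrices between the complement of the cuts and thin neighborhoods of them. This defines a rank two holomorphic bundle of degree zero on the Riemann sphere. Its sections are the row vectors $v$ for which $vZ_j^{-1}$ extends across the $j$th cut.

If the bundle were not trivial, the Birkhoff–Grothendieck theorem would give a nonzero section vanishing at infinity. But then $v(z)v(\bar z)^*$ extends across every cut and vanishes at infinity, so it is zero. On the real axis it equals $|v|^2$, a contradiction. So the bundle is trivial, and we take for the rows of $Y$ the basis of sections normalized at infinity.

Liouville's theorem gives $\det Y=1$ and uniqueness, and uniqueness gives the symmetry. Finally, $Y$ solves a Riemann–Hilbert problem on fixed loops about the cuts, with jumps analytic in the parameters. Since the bundle is trivial, the associated singular integral operator is invertible [C-G], and analytic dependence follows. $\square$

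We obtain functions $\Gamma:\mathbb T^n\to\mathbb R^3$, $F:\mathbb T^n\to SU(2)$ and $T:\mathbb T^n\to S^2$ by setting
$$Y=I+\Gamma/z+O(z^{-2}),\qquad F=Y(0),\qquad T=\mathrm{Ad}_Fe_3.\tag{4}$$

### 1.2 Frequencies and closure

By a *flow* we mean a real polynomial $f(\lambda)$ without constant term. Let $\langle\,\cdot\,\rangle_j$ denote $\frac1{2\pi i}\oint\cdot\,dz$ over a thin counterclockwise loop about the $j$th cut.

**Lemma 1.2.** *For each flow $f$ there are unique real numbers $\omega_0(f),\dots,\omega_n(f)$ such that*
$$Q_n\,\omega_0-\sum_{j=1}^n\omega_j\langle Q/R\rangle_j=\operatorname{Res}_{z=0}\frac{fQ}{R}\,dz\tag{5}$$
*for all polynomials $Q=Q_0+\dots+Q_nz^n$. The linear map $f\mapsto(\omega_0,\dots,\omega_n)$ is an isomorphism on flows of degree at most $n+1$.*

*Moreover, there is a function $\Omega_f$, holomorphic off the cuts and $0$, with principal part $f$ at $z=0$, such that $\Omega_f=\omega_0/z+O(z^{-2})$ at infinity and $(\Omega_f-\omega_j)/R$ is holomorphic near the $j$th cut.*

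*Proof.* Suppose that $Q_n$ and all the $\langle Q/R\rangle_j$ vanish. Summing over $j$ gives $Q_{n-1}=0$. Then $Q\,dz/R$ is a holomorphic differential on the Riemann surface of $R$ with zero $a$-periods, so $Q=0$. Hence the system (5) is nonsingular. Its coefficients are real by symmetry.

If the right side of (5) vanishes for $f=\lambda,\dots,\lambda^{n+1}$, then $Q$ has a zero of order $n+1$ at the origin, and again $Q=0$. This gives the isomorphism.

Let $\Pi$ be the principal part of $f/R$ at $0$. For $z$ outside the loops, put
$$\Omega_f=R(z)\Big[\Pi(z)-\sum_{j}\frac{\omega_j}{2\pi i}\oint_j\frac{d\zeta}{R(\zeta)(\zeta-z)}\Big].$$
Moving the $j$th loop across $z$ gives the behavior near that cut. The behavior at infinity is (5) for $Q=1,z,\dots,z^n$. $\square$

We call $\omega_1,\dots,\omega_n$ the *frequencies* of $f$, and $\omega_0$ its *drift*. Given two flows $f,g$ with frequency vectors $V,W$ and drifts $v,w$, define
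$$\gamma(\sigma,t)=\Gamma(\varphi^0+\sigma V+tW)+(\sigma v+tw)e_3.\tag{6}$$
In what follows, $F$ and $T$ are always evaluated at the same phases as $\Gamma$.

**Proposition 1.3.** *If $f=a\lambda$ with $a\neq0$, then $\gamma_\sigma=aT$, so that $s=|a|\sigma$ is arclength. If also $g=b_2\lambda^2+b_1\lambda$, then*
$$\gamma_t=\beta\,\gamma_s\times\gamma_{ss}+b_1T,\qquad\text{where }\ \beta=-b_2\operatorname{sgn}a.\tag{7}$$

*Proof.* Let $\varphi=\varphi^0+\sigma V+tW$ and
$$\Psi=Y\exp\big((\sigma\Omega_f+t\Omega_g)e_3\big)=I+\gamma/z+O(z^{-2}).$$
Near the $j$th cut we have $Y=H\,Z_j(\cdot\,;\varphi_j)$ and $\sigma\Omega_f+t\Omega_g=\varphi_j-\varphi_j^0+RP$, with $H$ and $P$ holomorphic. Writing $Z^0=Z_j(\cdot\,;\varphi^0_j)$, we get
$$\Psi=H\exp\big((\varphi_j-\varphi_j^0)e_3\big)\exp\big(PR\,\mathrm{Ad}_{Z^0}e_3\big)\,Z^0 .$$
The last factor does not depend on $\sigma$ or $t$, and the others are holomorphic across the cut. So $\Psi_\sigma\Psi^{-1}$ and $\Psi_t\Psi^{-1}$ are holomorphic for $z\ne0$. They vanish at infinity, and therefore equal their principal parts at $z=0$.

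Write $\mathrm{Ad}_Ye_3=T+zT_1+\cdots$, where $T_1\perp T$ because this vector has unit length. Then
$$\Psi_\sigma\Psi^{-1}=a\lambda T,\qquad \Psi_t\Psi^{-1}=b_2\lambda^2T+\lambda(b_2T_1+b_1T).$$
The first of these holds for any $g$. Expanding at infinity gives $\gamma_\sigma=aT$ and $\gamma_t=b_2T_1+b_1T$. The coefficient of $\lambda^2$ in the compatibility condition is $aT\times\gamma_t=b_2T_\sigma$, and (7) follows. $\square$

When $\beta=1$ and $b_1=0$, we call (6), or its image under a rigid motion, a *multiphase solution* of the LIE. It is *closed* if $V\in\mathbb Z^n$ and $v=0$, and then $\sigma\in\mathbb T$.

*Remark.* The matrix $R\,\mathrm{Ad}_\Psi e_3$ is a polynomial in $z$ that evolves by Lax equations. So these are the usual finite-gap solutions, whose spectral curve is the smooth Riemann surface of $R$, of genus $n-1$. Formulas for them in terms of theta functions are given in [C-I2].

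*Example.* Take one cut with center $0$, and let $f=\lambda$. Then $Y=Z$, and (5) gives $V=1/\delta$ and $v=\cos\theta$. At $t=0$, the curve (6) is the helix $\delta\sin\theta\,\nu(\varphi^0+\sigma/\delta)+\sigma\cos\theta\,e_3$.

### 1.3 Adding a small cut

We now add one cut to a configuration, and mark the new quantities with a hat.

**Lemma 1.4.** *Let the new cut have radius $\delta$, angle $\theta$, phase $\psi$, and a fixed center $c$ lying on no old cut. Put $h=\delta\sin\theta$. As $\delta\to0$,*
$$\hat\Gamma=\Gamma+h\big(\mathrm{Ad}_{Y(c)}\nu(\psi)+O(\delta)\big),\qquad \hat Y(c)=Y(c)\exp\big(-\theta\nu(\psi)\big)+O(\delta).\tag{8}$$
*The estimates hold with all derivatives in $(\varphi,\psi)$, uniformly in $\theta$ and on compact sets of configurations. If several cuts with distinct centers are added at once, their leading contributions to $\hat\Gamma$ add, with error $O(\max\delta^2)$.*

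*Proof.* Fix a closed disk $D$ about $c$ that misses the old cuts. We look for $\hat Y$ in the form $MY$ outside $D$ and $MYZ$ inside, where $M$ is holomorphic off $\partial D$ and $M(\infty)=I$. This requires $M_{\rm out}=M_{\rm in}J$ on $\partial D$, with $J=YZY^{-1}$. Equivalently,
$$M(z)=I-\frac1{2\pi i}\oint_{\partial D}\frac{M_{\rm in}(J-I)}{\zeta-z}\,d\zeta .$$
On $\partial D$ we have $\vartheta=\sum_{l\ge1}\delta^l\sin(l\theta)/\big(l(z-c)^l\big)$. Since $|\sin l\theta|\le l\sin\theta$,
$$J=I+\frac{h\,\mathrm{Ad}_{Y(z)}\nu(\psi)}{z-c}+O(h\delta).$$
The equation for $M_{\rm in}$ is therefore solved by a Neumann series in $L^2(\partial D)$, and $M_{\rm in}=I+O(h)$ together with its derivatives in the phases.

It follows that $M(c)=I+O(h)$, and that the coefficient of $1/z$ in $M$ at infinity is $h\,\mathrm{Ad}_{Y(c)}\nu(\psi)+O(h\delta)$. With (3), this gives (8). For several cuts, use several disks. $\square$

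When the center is $0$, the new curve is a coil about the old one.

**Lemma 1.5.** *Let $V\in\mathbb Z^n$, and suppose that $y(\sigma)=\Gamma(\varphi+\sigma V)$ is an embedding of $\mathbb T$ with $y'\cdot T$ nowhere zero. Add a cut with center $0$. If $\delta$ is small enough, then for all $\theta$, all $\psi$ and all integers $N$, the curve*
$$\hat y(\sigma)=\hat\Gamma(\varphi+\sigma V,\ \psi+N\sigma)$$
*is joined to $y$ by a path of embeddings that stay within $O(\delta)$ of $y$. Moreover,*
$$\hat y'\cdot\hat T=hN\big(\sin\theta+O(\delta)\big)+O(1).\tag{9}$$
*These statements are uniform on compact sets of data satisfying the hypothesis.*

*Proof.* For $\xi$ in the $e_1e_2$-plane, let $\Theta(\sigma,\xi)=y(\sigma)+\mathrm{Ad}_F\xi$. Its Jacobian at $\xi=0$ is $y'\cdot T$, so $\Theta$ embeds a solid torus $|\xi|\le r_0$. Consider the maps of $\mathbb T^2$ given by
$$\Sigma_0(\sigma,\eta)=\Theta(\sigma,h\nu(\eta)),\qquad \Sigma_1(\sigma,\eta)=\hat\Gamma(\varphi+\sigma V,\eta),$$
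and let $\Sigma_\kappa=(1-\kappa)\Sigma_0+\kappa\Sigma_1$ for $0\le\kappa\le1$.

By (8), $\Sigma_\kappa-\Sigma_0=O(h\delta)$ in $C^1$. Hence $\Theta^{-1}\Sigma_\kappa=(\tilde\sigma,\tilde\xi)$ satisfies $\tilde\sigma=\sigma+O(h\delta)$ and $\tilde\xi/h=\nu(\eta)+O(\delta)$ in $C^1$. The map $(\sigma,\eta)\mapsto(\tilde\sigma,\arg\tilde\xi)$ is thus $C^1$-close to the identity, so it is a diffeomorphism. Therefore every $\Sigma_\kappa$ is an embedding.

The curves $\Sigma_\kappa(\sigma,\psi+N\sigma)$ join $\hat y$ to $\Theta(\sigma,h\nu(\psi+N\sigma))$. Shrinking $h$ to zero in this last expression completes the path.

Finally, (8) gives
$$\hat y'=hN\big(\mathrm{Ad}_F\nu'+O(\delta)\big)+O(1),\qquad \hat T=\mathrm{Ad}_F(\cos\theta\,e_3+\sin\theta\,\nu')+O(\delta),$$
where $\nu'=e_3\times\nu$. This proves (9). $\square$

### 1.4 Frequencies of the coil

We continue with a new cut centered at $0$. Put $x=\cos\theta$ and $S=\lambda R_*$. By (3),
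$$S=\sqrt{1-2x\delta\lambda+\delta^2\lambda^2}\quad\text{for }|z|>\delta,\qquad S=-\delta\lambda+x+O(z)\quad\text{as }z\to0.\tag{10}$$
Given a real number $\mu$ and a real polynomial $G(\lambda)$, let $\hat f$ be the principal part of $\mu+GS$ at $z=0$. Its degree is $\deg G+1$, and its leading coefficient is $-\delta$ times that of $G$. Fix $r>0$ so that the disk $|z|\le r$ misses the old cuts.

**Lemma 1.6.** *Let $f$ be a flow, and let $x,\mu,G$ depend on $\delta$ in such a way that*
$$\mu+GS=f+O(\delta)\quad\text{on }|z|=r.\tag{11}$$
*Then $\hat\omega_j(\hat f)\to\omega_j(f)$ for $0\le j\le n$ as $\delta\to0$, and $\hat\omega_{n+1}(\hat f)=\mu+O(1)$. This is uniform on compact sets of data on which (11) is uniform.*

*Proof.* Let $\deg Q\le n+1$, and let $\langle\,\cdot\,\rangle$ denote $\frac1{2\pi i}\oint_{|z|=r}\cdot\,dz$. Since $\hat R=RR_*$, the function $GSQ/\hat R=G\lambda Q/R$ is holomorphic near the new cut. Also $\langle Q/\hat R\rangle=\langle Q/\hat R\rangle_{n+1}$. Hence
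$$\operatorname{Res}_{z=0}\frac{\hat fQ}{\hat R}\,dz=\langle(\mu+GS)Q/\hat R\rangle-\mu\langle Q/\hat R\rangle ,$$
and the system (5) for $\hat f$ reads
$$Q_{n+1}\hat\omega_0-\sum_{j=1}^n\hat\omega_j\langle Q/\hat R\rangle_j-(\hat\omega_{n+1}-\mu)\langle Q/\hat R\rangle=\langle(\mu+GS)Q/\hat R\rangle .$$

Regard $\hat\omega_{n+1}-\mu$ as the last unknown. As $\delta\to0$, the system converges to the one with $zR$ in place of $\hat R$ and $f$ in place of $\mu+GS$. In the limit, the equations with $Q$ divisible by $z$ are the old system (5) for $f$. The equation with $Q=1$ then determines the last unknown, since $\langle 1/(zR)\rangle=1/R(0)\neq0$. The limiting system is nonsingular, so the solutions converge. $\square$

We will satisfy (11) in three ways. By (10), $1/S=\sum_lP_l(x)\delta^l\lambda^l$ for $|z|>\delta$, where the $P_l$ are the Legendre polynomials. Recall that $|P_l|\le1$ on $[-1,1]$, that the zeros of $P_l$ are simple and lie in $(-1,1)$, and that consecutive polynomials have no common zero.

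Let $f=\sum_{i=1}^da_i\lambda^i$ with $a_d\ne0$, and suppose that $P_d(x)$ stays away from zero. Set
$$\mu=\frac{a_d}{\delta^dP_d(x)},\qquad \frac{f-\mu}{S}=\sum_{l\ge0}G_l\lambda^l,\qquad G_l=\sum_{i\le l}a_i\delta^{l-i}P_{l-i}(x)-\mu\delta^lP_l(x).\tag{12}$$
The choice of $\mu$ makes $G_d=O(\delta)$, and $G_l=O(\delta^{l-d})$ uniformly for $l>d$. So the terms with $l\ge d$ sum to $O(\delta)$ on $|z|=r$.

*Keeping the degree.* Take $\mu$ from (12) and $G=\sum_{l\le d-1}G_l\lambda^l$. Then (11) holds. We need only the cases $f=a\lambda$ and $g=b_2\lambda^2+b_1\lambda$, for which (10) gives
$$\hat a=\frac ax,\qquad \hat b_2=\frac{x\,b_2}{P_2(x)}-\delta b_1,\qquad \hat b_1=\frac{(1-x^2)\,b_2}{\delta P_2(x)}+xb_1.\tag{13}$$

*Lowering the degree.* Let $d\ge2$, let $x_0$ be a zero of $P_{d-1}$, and put
$$x=x_0+\delta\,\frac{a_{d-1}P_d(x_0)}{a_dP'_{d-1}(x_0)}.\tag{14}$$
Then
$$G_{d-1}=a_{d-1}-\frac{a_dP_{d-1}(x)}{\delta P_d(x)}+O(\delta)=O(\delta).$$
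So (11) holds with $\mu$ from (12) and $G=\sum_{l\le d-2}G_l\lambda^l$. Since $\delta^2G_{d-2}\to-a_dP_{d-2}(x_0)/P_d(x_0)\ne0$, the flow $\hat f$ has degree exactly $d-1$ for small $\delta$.

*Raising the degree.* Take $\mu=0$ and $G=f$. Then (11) holds with no condition on $x$, and $\hat f$ has degree exactly $d+1$.

*Remark.* By (13), a coil obeying the LIE has a core that moves at approximately $P_2(x)/x$ times the usual speed. With $m=1/x$, this is the extreme factor $\frac12(3/m-m)$ of [J-S].

## II. Iterated coils

Lowering the degree uses up the angle of one cut, and Lemma 1.5 shows that it does not change the knot type. We now repeat the operation.

### 2.1 The approximation theorem

A *motion* is a continuous map $X:\mathbb T\times\mathbb R\to\mathbb R^3$. It is *almost periodic* if it is a uniform limit of finite sums of terms $\operatorname{Re}(\mathbf a\,e^{i(l\sigma+\alpha t)})$, with $\mathbf a\in\mathbb C^3$, $l\in\mathbb Z$ and $\alpha\in\mathbb R$. A curve is *$\varepsilon$-isotopic* to an embedding $y$ if it is joined to $y$ by a path of smooth embeddings, each at uniform distance less than $\varepsilon$ from $y$.

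**Theorem 2.1.** *Let $X(\sigma,t)=A(\sigma,t)+t\mathbf w$, where $A$ is almost periodic and $\mathbf w\in\mathbb R^3$, and let $\varepsilon>0$.*

*(a) There is a closed multiphase solution $\gamma$ of the LIE with*
$$|\gamma(\sigma,t)-X(\sigma,t)|<\varepsilon\qquad\text{for all }\sigma\in\mathbb T,\ t\in\mathbb R .$$

*(b) Suppose that $X$ is smooth and periodic in $t$. Let $C$ be a closed set of times, invariant under the period, at which $X(\cdot,t)$ is an embedding. Then $\gamma$ can be chosen so that, in addition, $\gamma(\cdot,t)$ is embedded and $\varepsilon$-isotopic to $X(\cdot,t)$ for all $t\in C$.*

If the parameter is allowed to slide along the curve, the solution can be made periodic.

**Theorem 2.2.** *In case (b), there are a closed multiphase solution $\gamma$ and a constant $b$ such that $\gamma(\sigma+bt,t)$ satisfies the conclusions of (a) and (b) and is periodic in $t$. Its period is a multiple of that of $X$.*

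*Remarks.*

1. The hypothesis on $X$ in (a) is necessary. By (6), every closed multiphase solution has the form $A+t\mathbf w$. Two such motions at finite uniform distance have the same $\mathbf w$, so this class is closed under uniform limits.

2. In general the length of $\gamma$ must tend to infinity as $\varepsilon\to0$. Indeed, the LIE conserves $\oint\gamma\times d\gamma$, and this vector passes to uniform limits when the lengths are bounded.

For the proofs, rotate so that $\mathbf w=we_3$. After halving $\varepsilon$, we may replace $A$ by $X_0(\sigma,t\alpha)$, where $X_0(\sigma,\tau)$ is a trigonometric polynomial on $\mathbb T\times\mathbb T^m$ and $\alpha\in\mathbb R^m$. In case (b) we have $m=1$ and $w=0$; we then approximate in $C^1$, and regard $C$ as a compact set of values of $\tau$. In case (a) we take $C$ to be empty.

### 2.2 Epicycles

Consider a configuration of $n\geq n_0$ cuts, a vector $V\in\mathbb Z^n$, and an integer $n_0\times m$ matrix $\Lambda$. Give the cuts the phases
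$$\chi_j(\sigma,\tau)=\varphi_j^0+V_j\sigma+(\Lambda\tau)_j\quad(j\le n_0),\qquad\quad \psi_j+V_j\sigma\quad(j>n_0).$$
For fixed $\tau\in\mathbb T^m$ and $\psi\in\mathbb T^{n-n_0}$, evaluating $\Gamma$ at these phases gives a closed curve $y(\sigma)$. We say that the configuration *fits* $X_0$ if, for all $\tau$ and $\psi$:

- $|y-X_0(\cdot,\tau)|<\varepsilon$;
- when $\tau\in C$, the curve $y$ is $\varepsilon$-isotopic to $X_0(\cdot,\tau)$, and $y'\cdot T$ is nowhere zero.

By compactness, this is an open condition on the configuration.

**Lemma 2.3.** *After a translation of $X_0$, there are a configuration with $n=n_0$ and phases $\chi_j$ that fit $X_0$.*

*Proof.* We first arrange the position. Start with the cut of center $2$, radius $1$ and angle $\pi/2$, with constant phase $0$. Then $\Gamma=e_1$. For real $c>3$ we have $Y(c)=\exp(\vartheta(c)e_1)$, where $\vartheta(c)=\arctan\frac1{c-2}$. In coordinates,
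$$\mathrm{Ad}_{Y(c)}\nu(\chi)=\operatorname{Re}\Big(e^{i\chi}\big(1,\,-i\cos\vartheta(c),\,-i\sin\vartheta(c)\big)\Big).$$
The complex vectors on the right, for any three distinct values of $c$, span $\mathbb C^3$, because three points of a circle are not collinear. Using three new values of $c$ for each Fourier mode, we can write
$$X_0=\sum_jh_j\,\mathrm{Ad}_{Y(c_j)}\nu(\chi_j),$$
where $h_j>0$, the $c_j>3$ are distinct, and the $\chi_j$ are affine in $(\sigma,\tau)$ with integer slopes.

Add cuts with centers $c_j$, radii $\eta h_j$, angles $\pi/2$ and phases $\chi_j$. By Lemma 1.4, the new $\Gamma$ is $e_1+\eta X_0+O(\eta^2)$ in $C^1$. Dilating the configuration by $1/\eta$ replaces $Y(z)$ by $Y(\eta z)$, and so divides $\Gamma$ by $\eta$. For small $\eta$, then, $\Gamma$ is as close as we like in $C^1$ to a translate of $X_0$. Only the condition on $y'\cdot T$ remains, and for this we may assume $m=1$.

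We claim that there is a continuous $F_*:\mathbb T^2\to SU(2)$ such that $\mathrm{Ad}_{F_*}e_3$ is the unit tangent $\mathbf t$ of $X_0(\cdot,\tau)$ for $\tau\in C$. Suppose first that $C=\mathbb T$. The directions of the chords from $\sigma$ to $\sigma+\kappa$, for $0<\kappa<2\pi$, give a homotopy from $\mathbf t:\mathbb T^2\to S^2$ to $-\mathbf t$. So $\mathbf t$ has degree zero, and it lifts through the Hopf fibration. If $C\ne\mathbb T$, enlarge $C$ to a finite union of disjoint closed arcs on which $X_0$ is embedded. Then $\mathbf t$ lifts over the corresponding annuli, and the lift extends to $\mathbb T^2$ because $SU(2)$ is simply connected.

Now add a cut with center $0$, angle $\theta$ and an affine phase $\chi$ with integer slopes. By (8), this multiplies $F$ on the right by $\exp(-\theta\nu(\chi))$, up to $O(\delta)$, and it changes $\Gamma$ by $O(\delta)$ in $C^1$. We can do this any finite number of times, with radii decreasing as fast as we like. To make $F$ close to $F_*$, which will finish the proof, it suffices to show that products of such factors are dense in $C^0(\mathbb T^2,SU(2))$.

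Since $\nu(\chi+\pi)=-\nu(\chi)$, the closure of these products is a group $\mathcal G$. By the Lie product and commutator formulas, the generators of one-parameter subgroups of $\mathcal G$ form a closed Lie subalgebra of $C^0(\mathbb T^2,su(2))$. It contains
$$\nu(\chi)+\nu(-\chi)=2\cos\chi\,e_1\qquad\text{and}\qquad\nu(\chi)-\nu(-\chi)=2\sin\chi\,e_2$$
for every $\chi$. So it contains all continuous multiples of $e_1$ and $e_2$, and hence of $e_3$. Thus $\mathcal G$ contains a neighborhood of the identity. The group $C^0(\mathbb T^2,SU(2))$ is connected because $S^3$ is 2-connected, so $\mathcal G$ is the whole group. $\square$

### 2.3 Lowering the degrees

We fix the data of Lemma 2.3. Suppose that further cuts have been added, with integers $V_j$, and that $f,g$ are flows. The *defects* are the numbers
$$\omega_0(f),\qquad\omega_j(f)-V_j\ \ (1\le j\le n),\qquad\omega_0(g)-w,\qquad\omega_j(g)-(\Lambda\alpha)_j\ \ (1\le j\le n_0).\tag{15}$$
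From Step 3 below onward, $\beta-1$ is also counted as a defect. No condition is placed on the frequencies of $g$ at the added cuts.

If the defects vanish and the configuration fits $X_0$, then (6) has all the approximation and isotopy properties required in Theorem 2.1. By Proposition 1.3, it remains to achieve this with $\deg f=1$, $\deg g=2$, $\beta=1$ and $b_1=0$.

Each coil disturbs the defects slightly, so we work with families. Consider a configuration and flows $f,g$ that depend continuously on a point $u$ of a cube $B=[-1,1]\times\dots\times[-1,1]$. The integers $V_j$, the centers of the cuts, and the degrees $d=\deg f$ and $k=\deg g$ are to be independent of $u$. We call the family *admissible* if:

(i) the defects are paired one-to-one with the coordinates of $B$, and each is positive on one of the two corresponding faces and negative on the other;

(ii) the configuration fits $X_0$ at every $u$ where all the defects vanish.

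By the Poincaré–Miranda theorem, (i) implies that the defects have a common zero.

*Proof of Theorem 2.1.* Begin with the fixed configuration of Lemma 2.3. By Lemma 1.2, there are unique monic flows $f,g$ of degree $n_0+2$ whose defects are the coordinates of $u\in[-1,1]^{2n_0+2}$. This family is admissible.

Each of the steps below adds one cut with center $0$, in the following way. We choose a continuous function $x_0$ on the cube with $P_d(x_0)\ne0$, introduce a new coordinate $u'\in[-1,1]$, and take a large integer $N$. With $a_d$ the leading coefficient of $f$, we set
$$V_{n+1}=N\operatorname{sgn}\frac{a_d}{P_d(x_0)},\qquad \delta^d=\frac{a_d}{P_d(x_0)\,V_{n+1}\,(1+u'/2)}.\tag{16}$$
The sign is constant because the cube is connected. We then choose $x=x_0+O(\delta)$ in $(-1,1)$, and define $\hat f,\hat g$ by the rules of §1.4. The degree of $f$ is always kept or lowered.

*Step 1: lowering $f$.* Suppose $d\ge2$. Let $x_0$ be the largest zero of $P_{d-1}$, and take $x$ from (14). Lower the degree of $f$ and raise that of $g$. Repeat until $d=1$.

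*Step 2: lowering $g$.* Suppose $d=1$ and $k\ge3$. Let $x_0$ be the largest zero of $P_{k-1}$, which is positive, and take $x$ from (14) applied to $g$. Keep the degree of $f$ and lower that of $g$. Repeat until $k=2$.

From now on both degrees are kept. By (13),
$$\hat\beta=\frac{|x|}{P_2(x)}\,\beta+O(\delta).$$

*Step 3: setting the speed.* The sign of $\beta$ is constant on the cube. If it is positive, first add a cut with $x=x_0=1/2$, which makes it negative. The function $x/P_2(x)$ maps $(0,1/\sqrt3)$ homeomorphically onto $(-\infty,0)$. So we may introduce one more coordinate $u''\in[-1,1]$, and add a cut with $x=x_0\in(0,1/\sqrt3)$ determined by
$$\beta\,x/P_2(x)=1+u''/2 .$$
The new defect $\hat\beta-1=u''/2+O(\delta)$ is paired with $u''$. For large $N$, (13) shows that $\hat b_1$ is nowhere zero.

*Step 4: removing the sliding.* By (13), $\hat b_1=0$ exactly when
$$(1-x^2)\,b_2+\delta\,b_1\,xP_2(x)=0 .$$
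Let $x_0=-\operatorname{sgn}(b_1/b_2)$. The implicit function theorem gives a continuous solution $x=x_0+O(\delta)$, and the equation shows that $1-x^2>0$. Add this cut. Then $\hat b_1=0$ identically, and $\hat\beta=\beta+O(\delta)$.

We check that each of these additions preserves admissibility when $N$ is large. As $N\to\infty$, we have $\delta\to0$ uniformly on the enlarged cube.

For (i), Lemma 1.6 shows that the defects in (15) that were already present converge uniformly to their old values. In Step 4, so does $\hat\beta-1$. They therefore keep their signs on the faces. By Lemma 1.6, (12) and (16), the defect of $\hat f$ at the new cut is
$$\hat\omega_{n+1}(\hat f)-V_{n+1}=V_{n+1}\big(u'/2+o(1)\big),$$
and we pair it with $u'$.

For (ii), choose a compact neighborhood $\mathcal N$ of the common zero set of the old defects, on which the old configuration fits $X_0$. For large $N$, every common zero of the new defects lies over $\mathcal N$. Apply (8) to all the old curves with $u\in\mathcal N$, and Lemma 1.5 to those with $\tau\in C$. Both sets of curves are compact. So for large $N$ the new curves are within $\varepsilon$ of $X_0(\cdot,\tau)$, and are $\varepsilon$-isotopic to it when $\tau\in C$.

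It remains to see that $\hat y'\cdot\hat T\neq0$. In Step 1, $\sin\theta$ has a positive limit, and $N$ is comparable to $\delta^{-d}$ with $d\ge2$. Hence $hN\to\infty$, and (9) applies. In the other steps $\hat f=\hat a\lambda$. At a common zero of the defects its frequencies are the $V_j$ and its drift is zero, so $\hat y'=\hat a\hat T$ by Proposition 1.3.

After finitely many additions we reach the end of Step 4 with an admissible family. At a common zero of its defects, (6) is the required solution. $\square$

### 2.4 Closure in time

To obtain a periodic solution, we must make the remaining frequencies of $g$ rational multiples of $\alpha$. The next lemma shows that they cannot stay constant along a deformation. Its proof begins with a standard identity from the theory of period-preserving deformations (cf. [G-S]).

**Lemma 2.4.** *Let a configuration and flows $f=a\lambda$, $g=b_2\lambda^2+b_1\lambda$, with $ab_2\ne0$, depend smoothly on a real parameter $\kappa$. Suppose that the centers, the coefficient $b_2$ and all the frequencies of $f$ and $g$ are constant, and that both drifts vanish. Then the configuration and the flows are constant.*

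*Proof.* We work near $\kappa=0$. Put $p=\Omega_f$ and $q=\Omega_g$. Dots denote derivatives in $\kappa$, and primes denote derivatives in $z$.

Near a cut we have $p=\text{const}+\sqrt D\,P$ and $q=\text{const}+\sqrt D\,Q$, where $D=(z-E)(z-\bar E)$ and $P,Q$ are holomorphic. The constants do not depend on $\kappa$. In $\dot pq'-\dot qp'$ the terms $\dot DD'PQ/(4D)$ cancel, so this expression is holomorphic near the cut. It has a pole of order at most four at $0$. It is $O(z^{-5})$ at infinity, because the drifts vanish. Hence
$$\dot pq'-\dot qp'=0 .$$
On a small disk where $p'\neq0$, integrate $dz/d\kappa=-\dot p/p'$. This gives conformal maps $\phi_\kappa$, with $\phi_0$ the identity, such that
$$p_\kappa\circ\phi_\kappa=p_0,\qquad q_\kappa\circ\phi_\kappa=q_0 .$$

The functions $U=q'/p'$ and $U_1=(U'/p')^2$ are rational, and we claim that they generate $\mathbb C(z)$. By Lüroth's theorem they generate $\mathbb C(\zeta)$ for some rational function $\zeta$. The quadratic differential $dp^2=dU^2/U_1$ is a pullback under $\zeta$. It has a pole of order four at $z=0$, and its other poles are simple. Since $U$ has a simple pole at $0$, the map $\zeta$ is unramified there. So every point with the same image as $0$ is a pole of $dp^2$ of order at least four. Hence $0$ is the only such point, and $\zeta$ has degree one, as claimed.

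Thus, for each $\kappa$, the pair $(U,U_1)$ parametrizes a plane algebraic curve birationally. Because $\phi_\kappa$ preserves $U$ and $U_1$, this curve does not depend on $\kappa$, and $\phi_\kappa$ is a Möbius transformation.

Since $\phi_\kappa$ preserves $dp^2$, it fixes $0$. The point $\infty$ is a zero of $dp_\kappa^2$, so $\phi_\kappa^{-1}(\infty)$ is a zero of $dp_0^2$, and by continuity it is $\infty$. Hence $\phi_\kappa(z)=\rho z$. Comparing the leading terms of $dq^2$ at $0$ gives $\rho^4=1$, so $\rho=1$ by continuity.

Therefore $p'^2$ and $U$ do not depend on $\kappa$. The endpoints of the cuts are the points where $p'^2$ has odd order, and the flows are read off at $z=0$. $\square$

*Proof of Theorem 2.2.* Stop the construction after Step 3. Holding the $n$ centers fixed, regard all the radii and angles, together with $a,b_1,b_2$, as coordinates on an open set $\mathcal M\subset\mathbb R^{2n+3}$ on which $ab_2\neq0$. By (5), the $n+n_0+3$ defects are real-analytic on $\mathcal M$. Let $\mathcal Z$ be the set of points where they all vanish and the configuration fits $X_0$. It is an analytic subset of an open set, and hence a countable union of submanifolds.

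One of these submanifolds has dimension at least $n-n_0$. To see this, view the admissible family as a map from a cube of dimension $n+n_0+3$ into $\mathcal M$. Properties (i) and (ii) hold for all continuous maps uniformly close to this one, so all such maps meet $\mathcal Z$. If every submanifold had smaller dimension, a generic small translate of a smooth approximation would miss $\mathcal Z$.

On a submanifold of $\mathcal Z$ of dimension $n-n_0$, consider the map to $\mathbb R^{n-n_0}$ given by $(\omega_j(g))_{j>n_0}$. Here $b_2=\pm1$ and both drifts vanish, so by Lemma 2.4 its fibers contain no nonconstant smooth curve. By the constant rank theorem, it is a local diffeomorphism near any point of maximal rank. Its image therefore meets $\alpha\,\mathbb Q^{\,n-n_0}$.

At such a point, (6) defines a motion $\tilde\gamma$ that is periodic in $t$, has the required approximation and isotopy properties, and satisfies (7) with $\beta=1$. Put $b=b_1/a$. Replacing $g$ by $g-bf$ gives the closed multiphase solution $\gamma(\sigma,t)=\tilde\gamma(\sigma-bt,t)$ of (1). $\square$

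### 2.5 Knots that persist and knots that change

**Corollary 2.5.** *Let $L$ be a smooth oriented knot or link, and let $\mathcal U$ be a neighborhood of $L$. There are closed multiphase solutions of the LIE, one for each component, whose union is at all times an embedded link in $\mathcal U$, isotopic to $L$ within $\mathcal U$. This moving link is periodic in time.*

*Proof.* Apply Theorem 2.2 to each component, regarded as a motionless curve of period $2\pi$, with $C=\mathbb R$. Take $\varepsilon$ so small that the $\varepsilon$-neighborhoods of the components are disjoint and lie in $\mathcal U$. The periods obtained are multiples of $2\pi$, so there is a common one. $\square$

**Corollary 2.6.** *For any knot types $K_1,\dots,K_r$, some closed multiphase solution moves periodically and takes on these types, in this order, in every period. Consequently, a knot invariant that is a function of quantities conserved by the LIE, such as the Floquet spectrum, is constant.*

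*Proof.* Choose a smooth periodic motion that is an embedding of type $K_i$ at time $t_i$, where $t_1<\dots<t_r$ lie in one period. Apply Theorem 2.2 with $C$ consisting of the $t_i$ and their translates. $\square$

The solution may pass through other knot types between the prescribed times.

Our construction imposes exact relations on the frequencies, and some such relation is unavoidable. Call a closed multiphase solution *nonresonant* if the span of $V$, $W$ and $(1,\dots,1)$ has dense image in $\mathbb T^n$. Recall that a knot is *invertible* if it is isotopic to its reverse, and that non-invertible knots exist [T].

**Proposition 2.7.** *If a nonresonant closed multiphase solution is embedded for all time, then its knot type is invertible.*

*Proof.* Let $y_\varphi(\sigma)=\Gamma(\varphi+\sigma V)$. By the uniqueness in Lemma 1.1, conjugating $Y$ by $\exp(\eta e_3)$ adds $\eta$ to every phase, and conjugating by $\exp(\pi e_1)$ changes the sign of every phase. So $y_{\varphi+(\eta,\dots,\eta)}$ is a rotation of $y_\varphi$, and $y_{-\varphi}(\sigma)$ is a rotation of $y_\varphi(-\sigma)$.

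Hence, for all $\varphi$ near $-\varphi^0$, the curve $y_\varphi$ is embedded and isotopic to the reverse of $\gamma(\cdot,0)$. By nonresonance, one of these curves agrees with some $\gamma(\cdot,t)$, up to a rigid motion and a shift of $\sigma$. That curve is isotopic to $\gamma(\cdot,0)$. $\square$

### 2.6 Further research

We close with three questions that our method leaves open.

*Knots determined by their spectrum:* For which knots can the whole isospectral torus $\{y_\varphi:\varphi\in\mathbb T^n\}$ consist of embedded curves? The cable knots of [C-I3] are the natural starting point. Taking $\varphi=0$ in the last proof shows that such a knot must be strongly invertible.

*Economy of the coils:* We have no useful bound on the number of phases or on the length. For a motionless knot, the obstruction in the second remark of §2.1 disappears. Can the length then stay bounded as $\varepsilon\to0$?

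*Constant torsion:* The curves of [C-I1] belong to spectral curves with an additional symmetry, which our cuts do not respect. A symmetric version of §1.4 might give the analogous theorem for the sine-Gordon flow, and so for pseudospherical surfaces swept out by knotted asymptotic lines.
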